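\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}

\title{Distortion elements in groups of Hamiltonian diffeomorphisms\footnote{Keywords: distortion elements, Hamiltonian diffeomorphisms, inner rotations, partial partitions, automatic continuity. 2020 Mathematics Subject Classification: Primary 37C85; Secondary 37E30, 53D05, 57S05.}}
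\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every irrational rotation of the $2$-sphere is a distortion element in the group of smooth area-preserving diffeomorphisms. More generally, on any closed connected symplectic manifold, a $C^\infty$-recurrent Hamiltonian diffeomorphism whose periodic points have measure zero is distorted in the Hamiltonian group. We also prove that every homomorphism from this group to the diffeomorphism group of a closed manifold is continuous. The proofs use two tools: inner rotations whose angles depend on the cell, and partial partitions whose complements have summable measures.
\end{abstract}

\section{Introduction}

The aim of this paper is to exhibit distortion elements in the group $\Ham(M,\omega)$ of smooth Hamiltonian diffeomorphisms of a closed symplectic manifold. For a finite subset $S$ of a group $G$, let $|\cdot|_S$ be the word length on the subgroup $\langle S\rangle$. An element $f\in G$ of infinite order is a \emph{distortion element} if, for some finite $S$, we have $f\in\langle S\rangle$ and $|f^n|_S/n\to0$. By subadditivity, it is enough to check this along a subsequence.

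The Heisenberg group and $\mathrm{SL}(n,\Z)$, $n\ge3$, contain such elements. Ruling out distortion is therefore a way to rule out actions of these groups, and it has been an important tool in Zimmer's program. L.~Polterovich \cite{P} proved that $\Ham(M,\omega)$ has no distortion elements if $\pi_2(M)=0$. J.~Franks and M.~Handel \cite{FH} proved that a distortion element of $\Ham(S^2)$, the group of diffeomorphisms preserving area and orientation, can have only two periodic points. On closed surfaces, this leaves the Hamiltonian problem undecided exactly for the pseudo-rotations of the sphere, the simplest of which are the irrational rotations.

Franks and Handel asked whether these rotations are distorted among \emph{all} diffeomorphisms of $S^2$. D.~Calegari and M.~Freedman \cite{CF} showed that they are. Call $f$ \emph{recurrent} if $f^{q_n}\to\id$ in the $C^\infty$ topology for some sequence $q_n\to\infty$. A.~Avila \cite{A} proved that recurrent circle diffeomorphisms of infinite order are distorted, and E.~Militon \cite{Mi} extended this to the identity component of $\Diff^\infty(M)$ for every closed $M$. These proofs compress a fixed piece of the manifold into smaller and smaller disjoint balls, which volume-preserving maps cannot do. To our knowledge, the area-preserving question has remained open, and no distortion element of $\Ham(M,\omega)$ was known for any closed $M$. Our main result is the following.

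\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a closed connected symplectic manifold. Let $f\in\Ham(M,\omega)$ be recurrent, and suppose that its periodic points have measure zero. Then for every function $b:\N\to\R$ tending to infinity there are a finite set $S\subset\Ham(M,\omega)$ containing $f$ and integers $q_1<q_2<\cdots$ such that
\[
|f^{q_n}|_S\le b(q_n)\qquad\text{for all } n.
\]
In particular, $f$ is a distortion element of $\Ham(M,\omega)$.
\end{theorem}

Let $\mathcal A_\alpha(S^2)$ be the $C^\infty$-closure of the set of area-preserving conjugates of the rotation by $\alpha$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item If $(R_t)_{t\in\R/\Z}$ is a nontrivial Hamiltonian circle action and $\alpha$ is irrational, then $R_\alpha$ is a distortion element of $\Ham(M,\omega)$. This applies to the irrational rotations of $S^2$ and of $\mathbb CP^m$.
\item Every recurrent element of infinite order in $\Ham(S^2)$ is a distortion element.
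\item If $\alpha$ is Liouville, a generic element of $\mathcal A_\alpha(S^2)$ is a weakly mixing distortion element of $\Ham(S^2)$.
\end{enumerate}
\end{corollary}

Hence neither the topological hypothesis in \cite{P} nor the exceptional case in \cite{FH} can be removed.

One of our constructions is modelled on the work of S.~Banerjee, D.~Khurana and P.~Kunde \cite{BKK} on weak mixing for the projectivized derivative extension, which builds on \cite{AK,GK} and on earlier work of Kunde. As in that paper, one smooth area-preserving map can rotate many small cells rigidly, by angles that depend on the cell. In \cite{BKK} these \emph{inner rotations} distribute tangent directions. Here they provide a finitely generated group that can displace a ball of any size without disturbing its surroundings. We also control maps exactly on partial partitions generated by a small fundamental domain, while keeping the measures of the complements summable. In \cite{BKK} summability yields an invariant measurable Riemannian metric. Here it takes the place of compression.

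S.~Hurtado \cite{Hu} used Militon's work to prove that homomorphisms between diffeomorphism groups of closed manifolds are continuous. Our method gives the Hamiltonian counterpart.

\begin{theorem}\label{thm:cont}
Let $(M,\omega)$ be a closed connected symplectic manifold and $N$ a closed manifold. Every group homomorphism $\Phi:\Ham(M,\omega)\to\Diff^\infty(N)$ is continuous for the $C^\infty$ topologies.
\end{theorem}

Encoding a sequence of maps in an infinite product and recovering them by commutators is the strategy of \cite{CF,A,Mi}. Deducing compactness from bounds on word length is the strategy of \cite{Hu}. What is new here is a way to carry both out without changing volume. Our generators are smooth and not analytic, and we do not decide whether a non-recurrent pseudo-rotation can be distorted.

\section{Preliminaries}

\subsection{Background on symplectic dynamics}

Let $d=2m=\dim M$ and $\mu=\omega^m/m!$. A \emph{Hamiltonian} is a smooth function $H$ on $[0,1]\times M$. Its vector field is given by $\iota_{X_t}\omega=dH_t$, its flow is $\varphi_H^t$, and $\varphi_H=\varphi_H^1$. We put
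\[
I(H)=\int_0^1\!\!\int_M H_t\,d\mu\,dt .
\]
The isotopies $\varphi_H^t\varphi_K^t$ and $(\varphi_H^t)^{-1}$ are generated by
\[
(H\#K)_t=H_t+K_t\circ(\varphi_H^t)^{-1},\qquad \overline H_t=-H_t\circ\varphi_H^t .
\]
In particular,
\begin{equation}\label{eq:diff}
(\overline K\#H)_t=(H_t-K_t)\circ\varphi_K^t .
\end{equation}
If $\psi$ is symplectic, $H\circ\psi^{-1}$ generates $\psi\varphi_H^t\psi^{-1}$.

For a compact set $D$, let $\cH(D)$ be the space of Hamiltonians supported in $[0,1]\times D$, and let $\cH_0(D)=\{H\in\cH(D):I(H)=0\}$. With the product $\#$ and the $C^\infty$ topology, both are Polish groups. The words ``small'' and ``close'' always refer to the $C^\infty$ topology.

We write $[a,b]=aba^{-1}b^{-1}$. A diffeomorphism is \emph{supported in} a set if it fixes every point outside that set. Maps supported in disjoint sets commute.

We use three published results.
\begin{itemize}
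\item (Banyaga \cite{B}.) The group $\Ham(M,\omega)$ is simple. For an open ball $B\subset\R^d$, the kernel of the Calabi homomorphism $\Ham_c(B)\to\R$, $\varphi_H\mapsto I(H)$, is simple, and hence perfect.
\item (Ono \cite{O}.) The flux group of $(M,\omega)$ is discrete. This is not needed when $H^1(M;\R)=0$.
\item (\cite[Theorems 9.9 and 21.6]{Ke}.) Analytic subsets of a Polish space have the Baire property. If a non-meagre subset $E$ of a Polish group has the Baire property, then $EE^{-1}$ is a neighbourhood of the identity (Pettis).
\end{itemize}

\subsection{Charts and cells}

Multiplying $\omega$ by a constant does not change $\Ham(M,\omega)$. We may therefore fix a Darboux chart that identifies $(-3,3)^d$ with an open subset of $M$. Let $Q=[0,1]^d$. Since $\Ham(M,\omega)$ acts transitively, there are $\psi_1,\dots,\psi_A\in\Ham(M,\omega)$ such that the sets $\psi_a(\inte Q)$ cover $M$. A \emph{cell of radius} $r\le1/2$ is a set $\psi_a(\overline B(x,r))$ with $x\in Q$.

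\subsection{Preliminary lemmas}

A Weinstein neighbourhood of the diagonal identifies symplectomorphisms $g$ close to the identity with small closed $1$-forms $\sigma_g$. The zeros of $\sigma_g$ are the fixed points of $g$. An isotopy $g_t$ that starts at the identity and stays close to it is Hamiltonian if and only if all the forms $\sigma_{g_t}$ are exact; see \cite[Chapters 9 and 10]{MS}.

\begin{lemma}\label{lem:gen}
Every $g\in\Ham(M,\omega)$ close enough to the identity is the time-one map of a Hamiltonian $H^g$ with the following properties.
\begin{enumerate}
\item $I(H^g)=0$, and $H^g\to0$ as $g\to\id$.
\item If $g$ is the identity on a connected open set $O$, then $H^g$ is constant on $[0,1]\times O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_t$ correspond to $t\sigma_g$. The flux of this path is $\pm[\sigma_g]$. It is small and belongs to the flux group, so it vanishes. Thus $\sigma_g=dF$, where $F$ has mean zero.

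The graphs of $t\,dF$ in $T^*M$ are moved by the Hamiltonian $\pm F\circ\pi$, where $\pi$ is the bundle projection. Hence $g_t$ is generated by $\pm F\circ\pi_t$, where $\pi_t(y)$ is the projection of the point of $T^*M$ corresponding to $(g_t^{-1}y,y)$. The map $\pi_t$ fixes each critical point of $F$. Subtracting a constant to obtain $I=0$ gives $H^g$.
\end{proof}

A \emph{loop} is a Hamiltonian $L$ with $\varphi_L=\id$. If $L$ is small, the closed curve $\gamma_x(t)=\varphi_L^t(x)$ lies in a small ball, on which $\omega=d\lambda$. Its \emph{action}
\[
a_L(x)=\int_{\gamma_x}\lambda+\int_0^1L_t(\gamma_x(t))\,dt
\]
does not depend on $\lambda$. The next fact is standard.

\begin{lemma}\label{lem:loop}
If $L$ is a sufficiently small loop and $I(L)=0$, then $a_L\equiv0$.
\end{lemma}

\begin{proof}
Multiply the exact forms $\sigma_{\varphi_L^t}$ by $s\in[0,1]$. This gives a smooth family of small loops $L^s$. We normalize them so that $\int L^s_t\,d\mu=s\int L_t\,d\mu$. Then $L^0=0$, $L^1=L$ and $I(L^s)=0$.

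Closed trajectories are critical points of the action functional. Therefore $a_{L^s}(x)$ is independent of $x$, and
\[
\partial_sa_{L^s}(x)=\int_0^1(\partial_sL^s_t)(\varphi^t_{L^s}x)\,dt .
\]
The integral of the right side over $M$ is $\partial_sI(L^s)=0$. Hence $a_L=a_{L^0}=0$.
\end{proof}

We also need the usual fragmentation lemma \cite{B} in the following form.

\begin{lemma}\label{lem:frag}
Let $Y\subset M$ be compact and connected. Let $E_1,\dots,E_u$ be cells whose interiors cover $Y$ and each meet $Y$. For every sufficiently small $H\in\cH_0(Y)$ we have
\[
\varphi_H=\varphi_{K_1}\cdots\varphi_{K_u},\qquad K_l\in\cH_0(E_l),
\]
where $K_l\to0$ as $H\to0$.
\end{lemma}

\begin{proof}
Split $H$ by a fixed partition of unity subordinate to the interiors. The intersection graph of the interiors is connected. Fix a spanning tree and, for each edge, a bump function of integral one in the corresponding overlap. Starting at the leaves, use multiples of these bumps to pass the integral of each piece to its neighbour.

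We get $H=P_1+\dots+P_u$, where $I(P_l)=0$, $P_l$ is supported in a fixed compact subset of $\inte E_l$, and $P_l$ depends continuously and linearly on $H$. Put $(K_l)_t=(P_l)_t\circ\varphi^t_{P_1+\dots+P_{l-1}}$. Then $K_1\#\cdots\#K_u=H$, and $K_l\in\cH_0(E_l)$ when $H$ is small.
\end{proof}

The last lemma is a local form of perfectness. A smooth version has been obtained by Edtmair \cite{E}; for our purposes Banyaga's theorem and a category argument suffice. Let $B_r=B(0,r)\subset\R^d$. For a tuple $K=(K_1,\dots,K_{2p})$ of Hamiltonians, put
\[
w(K)=[\varphi_{K_1},\varphi_{K_2}]\cdots[\varphi_{K_{2p-1}},\varphi_{K_{2p}}].
\]

\begin{lemma}\label{lem:perf}
\begin{enumerate}
\item There are $p\in\N$ and $K^0\in\cH(\overline B_{3/2})^{2p}$ with the following property. For each neighbourhood $\cW$ of $K^0$, every sufficiently small $H\in\cH_0(\overline B_1)$ satisfies $\varphi_H=w(K)w(K')^{-1}$ for some $K,K'\in\cW$.
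\item There is $k\in\N$ with the following property. For each neighbourhood $\cU$ of $0$ in $\cH(\overline B_2)$ there are $n\in\N$ and a neighbourhood $\cV$ of $0$ in $\cH_0(\overline B_1)$ such that, for every $H\in\cV$, one can find $U_1,\dots,U_k\in\cU$ for which $\varphi_H$ is a product of at most $k$ commutators of words of length at most $n$ in $\varphi_{U_1},\dots,\varphi_{U_k}$.
\end{enumerate}
\end{lemma}

The point of (2) is that $k$ does not depend on $\cU$.

\begin{proof}
(1) Let $X_p=\cH(\overline B_{3/2})^{2p}$. For an open set $\cW\subset X_p$ define
\[
E_p(\cW)=\{H\in\cH_0(\overline B_1):\ \varphi_H=w(K)\text{ for some }K\in\cW\}.
\]
This is the projection of a Borel set, so it is analytic. By Banyaga's theorem for $B_{3/2}$, the sets $E_p(X_p)$ cover $\cH_0(\overline B_1)$. Fix $p$ such that $E_p(X_p)$ is non-meagre.

If every point of $X_p$ had an open neighbourhood $\cW$ with $E_p(\cW)$ meagre, countably many of these neighbourhoods would cover $X_p$, a contradiction. So there is $K^0$ such that $E_p(\cW)$ is non-meagre for every open $\cW\ni K^0$. Now apply Pettis' theorem in the group $\cH_0(\overline B_1)$.

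(2) The time-one maps of autonomous Hamiltonians generate a normal subgroup of $\Ham_c(B_2)$. It meets the kernel of the Calabi homomorphism nontrivially and takes every Calabi value, so it is the whole group. Hence there are autonomous Hamiltonians $F_1,\dots,F_r$, supported in $B_2$, such that each $\varphi_{K^0_i}$ is a word in the $\varphi_{F_j}$. Put $k=4p+r$.

Given $\cU$, choose $\nu\in\N$ such that $F_j/\nu\in\cU$ for all $j$, and note that $\varphi_{F_j}=(\varphi_{F_j/\nu})^\nu$. Choose $\cW$ so small that $\overline{K^0_i}\#K_i\in\cU$ for all $K\in\cW$ and all $i$. Then (1) expresses $\varphi_H$ as a product of $2p$ commutators. Each of their $4p$ entries has the form $\varphi_{K_i^0}\varphi_U$ with $U\in\cU$. These $4p$ Hamiltonians $U$, together with the $F_j/\nu$, are the required $U_1,\dots,U_k$.
\end{proof}

\subsection{Outline of the proofs}

In Section~\ref{sec:crit} we prove a criterion for bounding word lengths. A sequence of sufficiently small maps, supported in balls of small \emph{total volume}, can be encoded in finitely many generators, with bounds on the word lengths that are fixed in advance. The criterion requires a finitely generated group that can move balls and displace them locally. In Section~\ref{sec:constr} we build this group from inner rotations.

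The criterion does not apply directly to $g=f^q$, which moves almost every point. However, $g$ commutes with $f$. On a partial partition formed by the iterates of a few small cells, $g$ is therefore determined by its restriction to those cells. In Section~\ref{sec:fact} we show that what remains of $g$ is generated by a Hamiltonian supported in a set of small measure. Thus a single power of $f$ occupies arbitrarily little volume, and infinitely many powers can be encoded at once. The proofs are completed in Section~\ref{sec:proof}.

\section{Criterion for a bound on word length}\label{sec:crit}

In this section $S_0\subset\Ham(M,\omega)$ is a finite set such that $\Gamma_0=\langle S_0\rangle$ has the following two properties.

\begin{enumerate}[label={\bf(G\arabic*)}]
\item\label{G1} There is a dense subgroup $\Lambda\subset\R^d$ such that for each $v\in\Lambda$ some $\tau_v\in\Gamma_0$ satisfies $\tau_v(x)=x+v$ whenever $x$ and $x+v$ lie in $[-2,2]^d$.
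\item\label{G2} For each $x\in Q$ and $0<r\le1/2000$, some $s\in\Gamma_0$ is supported in $B(x,40r)$ and satisfies $s(B(x,r))\cap B(x,r)=\emptyset$.
\end{enumerate}

\begin{proposition}[Criterion for a bound on word length]\label{prop:crit}
Let $x_i\in Q$ and $r_i>0$, $i\ge1$, satisfy
\begin{equation}\label{eq:vol}
\sum_i r_i^d\le10^{-4d}.
\end{equation}
Then there are integers $L_i\ge1$ and neighbourhoods $\cV_i$ of $0$ in $\cH_0(\overline B(x_i,r_i))$ with the following property. For every choice of $H_i\in\cV_i$, $i\ge1$, there is a finite set $S\subset\Ham(M,\omega)$ such that $|\varphi_{H_i}|_S\le L_i$ for all $i$.
\end{proposition}

\paragraph{Key idea of proof.} We translate the balls to disjoint positions and write each $\varphi_{H_i}$ as a product of commutators in $k$ small maps. We then glue the small maps belonging to all the balls into $k$ diffeomorphisms. Property \ref{G2} lets us recover a commutator from one ball at a time.

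\begin{proof}
\emph{Step 1: Positions.} For each $i$ take a dyadic number in $[200r_i,400r_i)$. Cubes with these side lengths have total volume less than $1$. They can be placed in $Q$ as dyadic cubes with disjoint interiors. Indeed, place them in order of non-increasing size; at each step the occupied part is a proper union of dyadic cubes of the current size.

Choose $y_i$ within distance $r_i$ of the centre of the $i$th cube, with $y_i-x_i\in\Lambda$. The balls $B(y_i,80r_i)$ are pairwise disjoint. Put $\Omega_i=B(y_i,2r_i)$ and $t_i=\tau_{y_i-x_i}$. By \ref{G2} there is $s_i\in\Gamma_0$, supported in $B(y_i,80r_i)$, with $s_i(\Omega_i)\cap\Omega_i=\emptyset$.

\emph{Step 2: The neighbourhoods.} Conjugation by a homothety takes Hamiltonian flows to Hamiltonian flows. So Lemma~\ref{lem:perf}(2) applies to the pair $B(y_i,r_i)\subset\Omega_i$, with the same $k$ for every $i$. We apply it to the neighbourhood $\{\|U\|_{C^i}<2^{-i}\}$ and obtain $n_i$ and $\cV_i$ as follows. For each $H_i\in\cV_i$ there are
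\[
U_{i,1},\dots,U_{i,k}\in\cH(\overline\Omega_i),\qquad\|U_{i,l}\|_{C^i}<2^{-i},
\]
such that $t_i\varphi_{H_i}t_i^{-1}$ is a product of at most $k$ commutators of words of length at most $n_i$ in the maps $\varphi_{U_{i,l}}$. Define
\[
L_i=k\bigl(6n_i+4|s_i|_{S_0}\bigr)+2|t_i|_{S_0}.
\]
This number does not depend on the choice of the $H_i$.

\emph{Step 3: The generators.} Given the $H_i$, each series $\sum_iU_{i,l}$ converges in $C^\infty$. Let $A_l$ be the time-one map of its sum. It is supported in $\bigcup_i\Omega_i$ and equals $\varphi_{U_{i,l}}$ on $\Omega_i$. Put $S=S_0\cup\{A_1,\dots,A_k\}$.

Fix $i$. Let $b,c$ be words of length at most $n_i$ in the $\varphi_{U_{i,l}}$, and let $\hat b,\hat c$ be the same words in the $A_l$. Then $\hat b=bb'$ and $\hat c=cc'$, where $b'$ and $c'$ are supported in $\bigcup_{j\ne i}\Omega_j$. This union is disjoint from $B(y_i,80r_i)$. Hence
\[
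[\hat b,s_i]=[b,s_i]=b\tilde b,\qquad\text{where }\ \tilde b=s_ib^{-1}s_i^{-1}.
\]
The map $\tilde b$ is supported in $B(y_i,80r_i)\setminus\Omega_i$. So $\tilde b$ and $c'$ commute with each other and with $b$ and $c$, and
\[
\bigl[[\hat b,s_i],\hat c\bigr]=[b\tilde b,cc']=[b,c].
\]
The left side has length at most $6n_i+4|s_i|_{S_0}$. It follows that $|\varphi_{H_i}|_S\le L_i$.
\end{proof}

\section{Explicit constructions}\label{sec:constr}

\subsection{The translations $\tau_v$}

For $1\le i\le d$, cut off a linear Hamiltonian to get a flow $\theta_i^t$ on $M$ whose vector field equals the coordinate vector $e_i$ near $[-2,2]^d$. The maps $\theta_i^1$ and $\theta_i^{\sqrt2}$ generate all $\theta_i^t$ with $t\in\Z+\sqrt2\,\Z$. Let $\Lambda=(\Z+\sqrt2\,\Z)^d$ and
\[
\tau_v=\theta_d^{v_d}\cdots\theta_1^{v_1},\qquad v\in\Lambda .
\]
If $x$ and $x+v$ lie in $[-2,2]^d$, so does the path that joins them one coordinate at a time. Hence \ref{G1} holds.

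\subsection{The inner rotations $\rho$ and $\rho'$}

Let $h$ be a smooth radial function supported in $B(0,1)$ and equal to $|z|^2/2$ on $B(0,0.9)$. Put $h_{c,\varrho}(z)=\varrho^2h((z-c)/\varrho)$. Its flow is supported in $B(c,\varrho)$ and rotates $B(c,0.9\varrho)$ rigidly. Its time-$\pi$ map $J_{c,\varrho}$ is the half-turn $z\mapsto2c-z$ on $B(c,0.9\varrho)$.

For $j\ge0$ let
\[
\varrho_j=\frac{2^{-j}}{100},\qquad c_j=2^{-j}e_1,\qquad c_j'=2^{-j}e_2 .
\]
Choose $\nu_j\in\N$ so large that $\|h_{c_j,\varrho_j}\|_{C^j}\le2^{-j}\nu_j$. Let $\rho$ and $\rho'$ be the time-$\pi$ maps of the smooth Hamiltonians
\[
\sum_{j\ge0}\frac{h_{c_j,\varrho_j}}{\nu_j}\qquad\text{and}\qquad\sum_{j\ge0}\frac{h_{c'_j,\varrho_j}}{\nu_j}.
\]
Thus $\rho$ acts on a row of disjoint balls and $\rho'$ on a column, and the $j$th ball is turned by the angle $\pi/\nu_j$. Define
\[
S_0=\{\theta_i^1,\theta_i^{\sqrt2}:1\le i\le d\}\cup\{\rho,\rho'\}.
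\]

\begin{proposition}\label{prop:G2}
The set $S_0$ satisfies \ref{G1} and \ref{G2}.
\end{proposition}

\begin{proof}
It remains to prove \ref{G2}. Given $x$ and $r$, choose $j$ with $0.03\varrho_j<r\le0.06\varrho_j$. Choose $v\in\Lambda$ so that $w=c_j'+v-c_j$ satisfies $0.04\varrho_j<|w|<0.05\varrho_j$. Put
\[
a=\rho^{\nu_j},\qquad a'=\tau_v(\rho')^{\nu_j}\tau_v^{-1}.
\]
These maps are supported in $\bigcup_kB(c_k,\varrho_k)$ and in $\bigcup_lB(c'_l+v,\varrho_l)$, respectively. On the $j$th balls they equal $J_{c_j,\varrho_j}$ and $J_{c_j+w,\varrho_j}$.

Suppose that $B(c_k,\varrho_k)$ meets $B(c_l'+v,\varrho_l)$. We have
\[
c_l'+v-c_k=(2^{-j}-2^{-k})e_1+(2^{-l}-2^{-j})e_2+w .
\]
So both $|2^{-j}-2^{-k}|$ and $|2^{-l}-2^{-j}|$ are at most $0.03\max(2^{-j},2^{-k},2^{-l})$. This forces $k=l=j$. All other factors therefore cancel in the commutator, and
\[
[a,a']=[J_{c_j,\varrho_j},J_{c_j+w,\varrho_j}].
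\]
This map is supported in $B(c_j,1.05\varrho_j)$. On $B(c_j,\varrho_j/2)$ it is a composition of four half-turns, which is the translation by $-4w$. Since $|4w|>0.16\varrho_j$, it displaces $B(c_j,0.08\varrho_j)$.

Finally, choose $v'\in\Lambda$ with $|c_j+v'-x|<0.01\varrho_j$, and put $s=\tau_{v'}[a,a']\tau_{v'}^{-1}$. Then $s$ displaces $B(x,r)$ and is supported in $B(x,1.06\varrho_j)\subset B(x,40r)$.
\end{proof}

\subsection{Partial partitions}

From now on $f\in\Ham(M,\omega)$ is a map whose periodic points have measure zero.

\begin{proposition}\label{prop:tower}
For every $\delta>0$ there are $T\in\N$, cells $D_1,\dots,D_s$, smaller concentric cells $D_i''\subset\inte D_i$, and cells $E_1,\dots,E_u$ with the following properties.
\begin{enumerate}[label={\bf(D\arabic*)}]
\item\label{D1} The sets $f^j(D_i)$, $1\le i\le s$, $0\le j<T$, are pairwise disjoint.
\item\label{D2} The set $Y=M\setminus\bigcup_{i}\bigcup_{0\le j<T}f^j(\inte D_i'')$ is compact and connected. The interiors of the $E_l$ cover $Y$, and each of them meets $Y$.
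\item\label{D3} The sum of the $d$th powers of the radii of $D_1,\dots,D_s,E_1,\dots,E_u$ is less than $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and $T>\mu(M)/\varepsilon$. Rokhlin's lemma holds for every aperiodic invertible measure-preserving map, ergodic or not. Together with inner regularity, it gives a compact set $F$ such that $F,\dots,f^{T-1}F$ are disjoint and $T\mu(F)>\mu(M)-\varepsilon$. Some open neighbourhood $O$ of $F$ also has $T$ disjoint iterates.

Apply Vitali's covering theorem in each chart $\psi_a(\inte Q)$ in turn. We obtain finitely many disjoint cells $D_i\subset O$ with
\[
\mu(M)-\varepsilon<T\sum_i\mu(D_i)\le\mu(M).
\]
This gives \ref{D1} and $\sum_i\mu(D_i)<\varepsilon$. Take $D_i''$ so close to $D_i$ that $\mu(Y)<\varepsilon$. The set $Y$ is the complement of the interiors of finitely many disjoint smooth closed balls. It is connected because $d\ge2$.

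For each $a$, the compact set $\psi_a^{-1}(Y)\cap Q$ has measure less than $\varepsilon$. The cubes of a sufficiently fine grid in $Q$ that meet it also have total volume less than $\varepsilon$. Replace each such cube, of side $\ell$, by the concentric closed ball of radius $\sqrt d\,\ell$, and apply $\psi_a$. The resulting cells $E_l$ satisfy \ref{D2}, and the $d$th powers of their radii have sum less than $Ad^{d/2}\varepsilon$. Taking $\varepsilon$ small gives \ref{D3}.
\end{proof}

\section{Factorization of maps commuting with $f$}\label{sec:fact}

\begin{proposition}\label{prop:fact}
Fix the data of Proposition~\ref{prop:tower}. Every $g\in\Ham(M,\omega)$ that commutes with $f$ and is close enough to the identity can be written as
\begin{equation}\label{eq:fact}
g=\Bigl(\prod_{i=1}^s\prod_{j=0}^{T-1}f^j\varphi_{H_i}f^{-j}\Bigr)\,\varphi_{K_1}\cdots\varphi_{K_u},
\end{equation}
where $H_i\in\cH_0(D_i)$ and $K_l\in\cH_0(E_l)$. These Hamiltonians tend to $0$ as $g\to\id$.
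\end{proposition}

The same Hamiltonian $H_i$ is used on all $T$ levels. This is why only the volume of $D_i$, and not that of its iterates, enters \ref{D3}.

\begin{proof}
\emph{Step 1: The equivariant part.} Let $H=H^g$ be given by Lemma~\ref{lem:gen}. Choose concentric cells $D_i'$ with $D_i''\subset\inte D_i'$ and $D_i'\subset\inte D_i$. Let $\chi_i$ be a smooth function supported in $D_i$ and equal to $1$ on $D_i'$. Let $\beta_i$ be a smooth function of integral one supported in $D_i\setminus D_i'$. Put
\[
H_i=\chi_iH-I(\chi_iH)\beta_i\in\cH_0(D_i),\qquad P=\sum_{i=1}^s\sum_{j=0}^{T-1}H_i\circ f^{-j}.
\]
By \ref{D1}, $\varphi_P$ is the product in parentheses in \eqref{eq:fact}. The remainder $\xi=\varphi_P^{-1}g$ is generated by $R=\overline P\#H$, and $I(R)=0$. As $g\to\id$, we have $H_i,P,R\to0$ and $\xi\to\id$.

\emph{Step 2: The remainder is the identity outside $Y$.} Fix $i$ and $j$. Let $O=f^j(\inte D_i'')$ and $H'=H\circ f^{-j}$. Since $g$ commutes with $f$, we have $\varphi_{H'}=g$. Thus
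\[
L=\overline{H'}\#H
\]
is a loop with $I(L)=0$. It tends to $0$ as $g\to\id$, because $j<T$ and $T$ is fixed.

On $f^j(D_i')$ we have $P=H'$. If $g$ is close to the identity, the trajectories of $H'$ starting in $O$ stay in $f^j(\inte D_i')$, so they are also trajectories of $P$. Hence $\varphi_P=g$ on $O$, and $\xi$ is the identity on $O$. By \eqref{eq:diff} we also get
\begin{equation}\label{eq:RL}
R=L\quad\text{on }[0,1]\times O .
\end{equation}

\emph{Step 3: Its Hamiltonian vanishes outside $Y$.} By Lemma~\ref{lem:gen}(2), $H^\xi$ equals a constant $c$ on $[0,1]\times O$. We claim that $c=0$.

The Hamiltonian $L'=\overline{H^\xi}\#R$ is a small loop with $I(L')=0$. The flow of $H^\xi$ fixes $O$ pointwise. So \eqref{eq:diff} and \eqref{eq:RL} give
\[
L'=L-c\quad\text{on }[0,1]\times O .
\]
Let $x$ be the image under $f^j$ of the centre of $D_i$. For $g$ close to the identity, the $L$-trajectory of $x$ stays in $O$, so it is also the $L'$-trajectory of $x$. Hence $a_{L'}(x)=a_L(x)-c$. Both actions vanish by Lemma~\ref{lem:loop}, and the claim follows.

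This holds for all $i$ and $j$, so $H^\xi\in\cH_0(Y)$. By \ref{D2} and Lemma~\ref{lem:frag}, $\xi=\varphi_{K_1}\cdots\varphi_{K_u}$ with $K_l$ as required.
\end{proof}

\section{Application of the criterion}\label{sec:proof}

By Proposition~\ref{prop:G2}, the criterion of Section~\ref{sec:crit} holds on every closed connected symplectic manifold.

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $n\ge1$ apply Proposition~\ref{prop:tower} with $\delta=2^{-n}10^{-4d}$, and let $T_n$ be the resulting height. List the cells $D$ and $E$ from all stages, with repetitions, as
\[
\psi_{a(i)}\bigl(\overline B(x_i,r_i)\bigr),\qquad i\ge1 .
\]
Let $J_n$ be the finite set of indices that come from stage $n$. By \ref{D3}, condition \eqref{eq:vol} holds. Let $L_i$ and $\cV_i$ be given by Proposition~\ref{prop:crit}, and put
\[
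\ell_n=\sum_{i\in J_n}T_n\,(L_i+2+2T_n).
\]
No power of $f$ has been chosen so far.

Now use recurrence to choose $q_n>q_{n-1}$ with two properties:
\begin{itemize}
\item $b(q_n)\ge\ell_n$;
\item $f^{q_n}$ is so close to the identity that Proposition~\ref{prop:fact} applies at stage $n$, and the Hamiltonian $G_i$ it assigns to the $i$th cell satisfies $G_i\circ\psi_{a(i)}\in\cV_i$ for every $i\in J_n$.
\end{itemize}
Apply Proposition~\ref{prop:crit} to the whole sequence $(G_i\circ\psi_{a(i)})_{i\ge1}$. Let $S$ be the resulting finite set, enlarged by $f,\psi_1,\dots,\psi_A$. Then $|\varphi_{G_i}|_S\le L_i+2$ for all $i$.

In the factorization \eqref{eq:fact} of $f^{q_n}$, each $\varphi_{G_i}$ with $i\in J_n$ occurs at most $T_n$ times, conjugated by some $f^j$ with $0\le j<T_n$. Therefore
\[
|f^{q_n}|_S\le\ell_n\le b(q_n).
\]
The map $f$ has infinite order, since almost no point is periodic. Taking $b(q)=\sqrt q$ shows that it is a distortion element.
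\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The map $R_\alpha$ is recurrent. A periodic point of $R_\alpha$ is fixed by a dense subgroup of the circle, and hence by the whole circle. The fixed set of the action is a finite union of submanifolds of positive codimension, so Theorem~\ref{thm:main} applies.

(2) By \cite{KP}, an orientation-preserving homeomorphism of $S^2$ that is $C^0$-recurrent and is not the identity has exactly two fixed points. Applying this to the powers of $f$ shows that $f$ has only two periodic points.

(3) Recurrence is a $G_\delta$ condition and holds for all conjugates of the rotation. It is therefore generic in $\mathcal A_\alpha(S^2)$. Weak mixing is generic in $\mathcal A_\alpha(S^2)$ for Liouville $\alpha$ by \cite{FS}, and it implies infinite order. Now apply (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:cont}}

Write $G=\Ham(M,\omega)$.

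\begin{lemma}\label{lem:length}
Every function $\ell:G\to[0,\infty)$ with $\ell(gh)\le\ell(g)+\ell(h)$ is bounded on some neighbourhood of the identity.
\end{lemma}

\begin{proof}
Suppose not. For $i\ge1$, cover $M$ by the interiors of finitely many cells of radius $r_i=2^{-i}10^{-4}$. By Lemmas~\ref{lem:gen} and~\ref{lem:frag}, there is one of these cells, say $E$, such that $H\mapsto\ell(\varphi_H)$ is unbounded on every neighbourhood of $0$ in $\cH_0(E)$. Conjugation by $\psi_a$ changes $\ell$ by a bounded amount. So we may assume that $E=\overline B(x_i,r_i)$ with $x_i\in Q$.

Take $L_i$ and $\cV_i$ from Proposition~\ref{prop:crit}, and choose $H_i\in\cV_i$ with $\ell(\varphi_{H_i})>iL_i$. The proposition gives a finite set $S$ with $|\varphi_{H_i}|_S\le L_i$. Then $\ell(\varphi_{H_i})\le CL_i$, where $C$ is the maximum of $\ell$ on $S\cup S^{-1}\cup\{\id\}$. This is a contradiction for $i>C$.
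\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
\emph{Step 1: Compactness.} Let $\|\cdot\|_r$ be the operator norm on $C^r(N)$. The function
\[
\ell_r(g)=\log\max\bigl(\|\Phi(g)^*\|_r,\ \|\Phi(g^{-1})^*\|_r\bigr)
\]
is nonnegative and subadditive. By Lemma~\ref{lem:length}, for each $r$ the maps $\Phi(g)^{\pm1}$ are bounded in $C^r$ for $g$ in some neighbourhood of the identity. By the Arzel\`a--Ascoli theorem, whenever $g_n\to\id$, the sequence $\Phi(g_n)$ has a subsequence that converges in $\Diff^\infty(N)$.

Let $\cK$ be the set of all such limits. It is a subgroup normalized by $\Phi(G)$. It is closed, by a diagonal argument, and bounded in every $C^r$, so it is compact. By averaging, $\cK$ preserves a Riemannian metric. Hence it is a compact Lie group.

\emph{Step 2: $\Phi(G)$ commutes with $\cK$.} First, $G$ has no nontrivial finite-dimensional linear representation. Such a representation would be faithful, since $G$ is simple. Choose disjoint balls in $M$, and non-commuting $a_n,b_n\in G$ supported in the $n$th ball. The linear spaces of matrices commuting with $a_1,\dots,a_n$ would then decrease strictly with $n$, as the elements $b_n$ show. This is impossible.

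So $G$, acting by conjugation through $\Phi$, acts trivially on the Lie algebra of $\cK$, and hence on the identity component $\cK^0$. Being infinite and simple, it also acts trivially on the finite group $\cK/\cK^0$. An automorphism with these two properties has the form $\kappa\mapsto z(\kappa)\kappa$ with $z(\kappa)$ central in $\cK^0$, and any two such automorphisms commute. Since $G$ is perfect, it acts trivially on $\cK$. Therefore $\cK$ is central in the closure of $\Phi(G)$.

\emph{Step 3: Continuity.} Let $g_n\to\id$. We must show that $\Phi(g_n)\to\id$. By Lemmas~\ref{lem:gen} and~\ref{lem:frag}, we may assume that $g_n=\varphi_{H_n}$, where $H_n\to0$ in $\cH_0(E)$ for a fixed cell $E$. Transport Lemma~\ref{lem:perf}(1) to $E$. For large $n$ it gives
\[
g_n=w(K^n)\,w(K'^n)^{-1},\qquad K^n\to K^0,\quad K'^n\to K^0 .
\]
By Step 1, every subsequence has a further subsequence along which $\Phi(\varphi_{K^n_i})\to\Phi(\varphi_{K^0_i})\kappa_i$ for each $i$, with $\kappa_i\in\cK$. We may require the same for $K'^n$, with other elements of $\cK$. By Step 2 these elements cancel in commutators. So $\Phi(w(K^n))$ and $\Phi(w(K'^n))$ both tend to $\Phi(w(K^0))$ along this subsequence. It follows that $\Phi(g_n)\to\id$.
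\end{proof}

\end{document}
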